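\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\h}{\hbar}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\vf}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\dl}{d\log}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Fr}{\mathrm{Fr}}
\newtheorem{defi}{Definition}
\newtheorem{pred}{Proposition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\begin{document}

\begin{center}
{\Large\bf Deformation Quantization over the Integers\\[0.3cm]
without Formality Theorems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Fedosov quantization of a smooth affine symplectic
scheme over $\Z[1/N]$, $6|N$, is defined over $\Z[1/N][[q-1]]$,
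$q=e^{\h}$, whenever the symplectic form comes from a class in $K_2$
or, more generally, satisfies a Tate condition. At a root of unity of
order $p^m$ the resulting algebra is finite over its center, and the
center recovers the $p$-adic completion of the original Poisson
algebra. No cluster structure or group symmetry is assumed.
\end{abstract}

\section{Introduction}
Both general constructions of star-products, Kontsevich's formality
theorem \cite{K} and Fedosov's recursion \cite{F}, divide by every
prime. The quantum algebras met in practice behave better. The Moyal
product on a torus has factorials in its denominators, but in the
variable $q=e^{\h}$ it is the relation $xy=qyx$. In this form it can
be reduced modulo $p$ and specialized at roots of unity. It is a basic
problem to find out which symplectic varieties have quantizations of
this kind.

In \cite{D} V. Dolgushev used a Fedosov resolution to identify the
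Hochschild cohomology ring of a quantized symplectic manifold with its
De Rham cohomology. This result shows why no formality theorem is
needed in characteristic zero: locally all derivations are inner and
all deformations are trivial, so the local models can be glued. Over
the integers the argument breaks down at once. For example,
$(1+q+\dots+q^{p-1})^{-1}[x^p,\,\cdot\,]$ is an integral derivation of
the quantum torus which is not locally inner. Our remedy is to use
only those isomorphisms which respect the centers at roots of unity.
We show that a class in $K_2$ provides local models, that such
isomorphisms between them exist, and that they are unique up to limits
of inner automorphisms. This yields an integral quantization, together
with quantum Frobenius maps, for every smooth affine scheme whose
symplectic form comes from $K_2$.

The expectation that $K_2$ is the classical datum behind a
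$q$-deformation is not new. It underlies the work of Fock and
Goncharov \cite{FG1}, \cite{FG} and is often attributed to Kontsevich;
for Lagrangian curves see \cite{GS}. The constructions known to us use
additional structure, such as a cluster atlas \cite{BZ}, \cite{FG} or
a scattering diagram on a surface \cite{Bou}. The quantum Frobenius map
of a cluster variety is in \cite{FG}. The closest general result is
due to Bezrukavnikov and Kaledin \cite{BK}. It concerns locally exact
symplectic forms over a field of characteristic $p$, whereas our forms
are never locally exact modulo $p$. To our knowledge there has been no
general integrality theorem for them.

We borrow several ideas. Rigidifying a quantization by its center comes
from \cite{BK}, and gluing by quantized graphs is familiar from
\cite{PS}. The symbol map of Appendix A is Kato's \cite{Kato}.
Equation (\ref{Dwork}) is a version of the Dwork-type condition used in
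\cite{GSWZ} for the admissible series of \cite{KS}; its classical limit
appears in \cite{SVW}.

Section 2 contains the definitions and the two main theorems. In
section 3 we construct the local models, glue them, and compare the
result with Fedosov's product. Section 4 gives a corollary and a partial
converse. Appendix A treats the symbol map, and Appendix B proves a
Poincar\'e lemma for differential polynomials.

We always write $q=e^{\h}=1+t$, and $\Phi_m(q)$ denotes the cyclotomic
polynomial of order $p^m$. A $p$-adic limit of power series is taken
coefficient by coefficient. A Frobenius lift is a ring endomorphism
congruent to $a\mapsto a^p$ modulo $p$.

\section{Integral star-products on a symplectic affine scheme}
Let $N$ be divisible by $6$. Let $R$ be a smooth $\Z[1/N]$-algebra of
relative dimension $2n\ge2$ with a symplectic form $\om$. The sign of
the Poisson bracket is chosen so that $\{x,y\}=xy$ for
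$\om=\dl x\wedge\dl y$.

A polydifferential operator on $R_{\Q}=R\otimes\Q$ is {\it integral} if
it preserves $R$. A power series of operators is integral if its
coefficients in the variable $t$ are. In particular, an integral
star-product
$$
a\star b=ab+\frac t2\{a,b\}+\sum_{k\ge2}t^kB_k(a,b)
$$
makes $R[[t]]$ an associative algebra. An {\it equivalence} of
star-products is an isomorphism of the form $1+\sum_{k\ge1}t^kG_k$,
where the $G_k$ are differential operators with $G_k(1)=0$.

Fix a torsion free symplectic connection $\nabla$ over $R_{\Q}$. We
denote by $*_{\nabla}$ the Fedosov product on $R_{\Q}[[\h]]$ with the
representative $-\om/\h$, that is, with no correction to the Weyl
curvature (see \cite{F} or \cite[section 3.1]{D}). For a prime
$p\nmid N$, let $R_p$ be the $p$-adic completion of $R$.

\begin{defi}
The form $\om$ is a Tate form if for every $p\nmid N$ there are a
Frobenius lift $\vf$ of $R_p$ and a form
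$\alpha\in R_p\otimes_R\Om^1_R$ such that
\begin{equation}\label{Tate}
\om-p^{-2}\vf^*\om=d\alpha\,.
\end{equation}
\end{defi}
Let $\mathcal K_2$ be the Zariski sheaf of Milnor $K_2$-groups on
${\rm Spec}\,R$, and let $\dl$ send the symbol of two units $a,b$ to
$\dl a\wedge\dl b$. We say that $\om$ {\it comes from} $K_2$ if
$\om=\dl\kappa$ for a global section $\kappa$ of $\mathcal K_2$. An
example is any nondegenerate sum $\sum\dl a_i\wedge\dl b_i$, with any
number of terms. By proposition \ref{K2}, a form coming from $K_2$ is a
Tate form.

Our main results are the following.

\begin{teo}
Suppose that $\om$ is a Tate form, for instance that it comes from
$K_2$. Then $*_{\nabla}$ is equivalent to an integral star-product
$\star$. Thus the Fedosov quantization is defined over $\Z[1/N][[q-1]]$.
\end{teo}

Put $A=(R[[t]],\star)$. If $\zeta$ is a root of unity of order $p^m$,
with $p\nmid N$ and $m\ge1$, the algebra $A_{\zeta}=A/\Phi_m$ has the
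underlying module $R_p[\zeta]=R_p[q]/\Phi_m$.

\begin{teo}
The product $\star$ can be chosen so that, for all such $\zeta$, there
is a $\Z_p[\zeta]$-algebra isomorphism $\Fr$ from the commutative ring
$R_p[\zeta]$ onto the center of $A_{\zeta}$ with the following
properties.
\begin{enumerate}
\item $\Fr(a)\equiv a^{p^m}$ modulo $\zeta-1$ for $a\in R_p$.
\item If $a,b\in R_p$ and $\tilde a,\tilde b\in A$ lift
$\Fr(a),\Fr(b)$, then
$$
[\tilde a,\tilde b]\equiv(q^{p^{2m}}-1)\,\Fr(\{a,b\})\mod\Phi_m^2\,.
$$
\item $A_{\zeta}$ is projective of rank $p^{2nm}$ over its center, and
$A_{\zeta}[1/p]$ is an Azumaya algebra.
\end{enumerate}
\end{teo}

{\bf Remark.} For $\om=c^{-1}\dl x\wedge\dl y$ with an algebraic
constant $c$, the Moyal relation is $xy=(1+t)^cyx$. If $\binom cp$ is
$p$-integral, then $c^p\equiv c$ modulo $p$. This is the simplest way to
see why Frobenius should enter the hypothesis. See also proposition
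\ref{converse}.

\section{Gluing of $p$-adic quantum tori}
Until the last step of the proof we fix $p\nmid N$, together with $\vf$
and $\alpha$ satisfying (\ref{Tate}).

\subsection{Reminder on frames and descent}
By a {\it patch} we mean a $p$-complete, $p$-torsion free
$R_p$-algebra $S$ such that $S/p$ is flat over $R/p$ and its relative
Frobenius is an isomorphism. Then $S/p$ is reduced and $S/p^m$ is
formally \'etale over $R/p^m$. Hence $\vf$, the differential $d$ and all
integral operators extend to $S$, uniquely and functorially. Forms and
integral operators on $S$ are obtained from those on $R$ by applying
$S\otimes_R$.

A {\it cover} is a map of patches $S\to S'$ which is faithfully flat
modulo $p$. A functor $\mathcal F$ from patches to abelian groups is
{\it acyclic} if the complex
$$
0\to\mathcal F(S)\to\mathcal F(S')\to
\mathcal F(S'\hat\otimes_SS')\to\dots
$$
is exact for every cover. By faithfully flat descent, $S/p^m$, forms,
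and integral polydifferential operators give acyclic functors.

\begin{pred}\label{acyclic}
Let $\cB(S)$ be the $p$-adic closure of $dS$ in $\Om^1_S$. The functor
$\cB$ is acyclic.
\end{pred}

Before the proof we introduce coordinates. A {\it frame} is a tuple
$z=(z_1,\dots,z_{2n})$ of units of $S$ such that the $\dl z_i$ form a
basis of $\Om^1_S$. Frames exist Zariski locally on $S/p$. Let $\pa_i$
be the dual derivations. A frame is a $p$-basis of $S/p$, and $S/p^m$ is
formally \'etale over $(\Z/p^m)[z^{\pm1}]$. This has two consequences.

First, $z_i\mapsto u_iz_i$ extends to a homomorphism
$S\to S[[u_1-1,\dots,u_{2n}-1]]$. Its coefficients
$\binom{\pa}{\mu}=\prod\binom{\pa_i}{\mu_i}$ form a basis of the
integral differential operators. In particular,
$\ga_i^s=q^{s\pa_i}$ is an automorphism of $S[[t]]$ for $s\in\Z_p$.
Note also that a polydifferential operator is determined by its values
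on Laurent monomials in $z$.

Second, there is a unique Frobenius lift $\vf_z$ with
$\vf_z(z_i)=z_i^p$, and
\begin{equation}\label{decomp}
\pa_i\vf_z=p\,\vf_z\pa_i\,,\qquad
S=\bigoplus_{0\le\mu_i<p^m}z^{\mu}\vf_z^m(S)\,.
\end{equation}
On the summand labelled by $\mu$, the operator $\pa_i$ acts by $\mu_i$
modulo $p^m$, and $\ga_i$ acts by $q^{\mu_i}$ modulo $q^{p^m}-1$.

\medskip\noindent
{\bf Proof of proposition \ref{acyclic}.}
Let $Z_m(S)$ be the kernel of $d$ on $S/p^m$. By (\ref{decomp}), if
$df\equiv0$ modulo $p^j$, then $f$ is a $p^j$-th power modulo $p$.
Conversely, $d(a^{p^j})\equiv0$ modulo $p^j$. So the filtration of
$Z_m(S)$ by powers of $p$ has $m$ quotients, each identified with $S/p$
by a power of Frobenius. Thus $Z_m$ is acyclic, and so is
$d(S/p^m)=(S/p^m)/Z_m(S)$. The functor $\cB$ is the inverse limit of
the latter functors along surjective maps. $\Box$
\medskip

For a frame $z$ and a skew-symmetric integer matrix $\Pi$, the Moyal
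product
\begin{equation}\label{Moyal}
f*g={\rm mult}\circ
q^{\frac12\sum\Pi_{ij}\pa_i\otimes\pa_j}(f\otimes g)
\end{equation}
is integral, because its coefficients are $\Z_p$-valued polynomials in
the $\pa_i\otimes1$ and $1\otimes\pa_j$. By (\ref{decomp}), $\vf_z^m$
is a homomorphism from $S$ to the center of $(S[[t]],*)/\Phi_m$.

\begin{pred}\label{extend}
Let $\hat z_i=z_i+O(t)$ be integral series of differential operators
such that $\hat z_i\hat z_j=q^{\Pi_{ij}}\hat z_j\hat z_i$. Then
$z_i\mapsto\hat z_i$ extends uniquely to an action
$f\mapsto\hat f=f+O(t)$ of the algebra (\ref{Moyal}) on $S[[t]]$, given
by an integral series of bidifferential operators.
\end{pred}
{\bf Proof.} The relations define the action of the monomials. Write
it as $\widehat{z^{\nu}}=z^{\nu}U(\nu)$, $\nu\in\Z^{2n}$. Then
$$
U(\nu+e_i)=q^{-\Pi(e_i,\nu)/2}\,z^{-\nu}(z_i^{-1}\hat z_i)z^{\nu}\,
U(\nu)\,.
$$
The factor in front of $U(\nu)$ is $1+O(t)$, and its coefficients are
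polynomial in $\nu$. By induction on the power of $t$, the coefficients
of $U(\nu)$ are polynomial in $\nu$ as well. Their values are integral,
so $U(\nu)=\sum\binom{\nu}{\mu}U_{\mu}$ with integral $U_{\mu}$. Put
$\hat f=\sum\big(\binom{\pa}{\mu}f\big)U_{\mu}$. Multiplicativity and
uniqueness can be checked on monomials. $\Box$
\medskip

We will need the following {\it testing principle}. Consider ring
homomorphisms on $S$ of the form $f\mapsto T(\vf_z^mf)$ modulo $\Phi_m$,
where $T$ is an integral equivalence or an action as in proposition
\ref{extend}. Two such homomorphisms with the same target, possibly for
different $z$, coincide if they agree on some frame. Indeed, modulo
$p^k$ only operators of bounded order occur. For large $M$ these
commute with every $b=a^{p^M}$, and $\vf_z^m(b)\equiv b^{p^m}$. So both
homomorphisms send $b$ to $b^{p^m}$ modulo $p^k$. Such elements $b$ and
a frame generate the ring $S/p^k$.

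Finally, extend $\vf_z$ to a Frobenius lift $\phi$ of the commutative
ring $S[[t]]$ by $\phi(q)=q^p$. For a unit $F$ put
$$
\ell(F)=\frac1p\log\frac{F^p}{\phi(F)}\in S[[t]]\,.
$$
The homomorphism $\ell$ commutes with all $\ga_i^s$ and with the
involution $\tau:q\mapsto q^{-1}$. Since
\begin{equation}\label{ell}
\ell(1+t^kf)=t^k(1-p^{k-1}\vf_z)f+O(t^{k+1})\,,\qquad f\in S\,,
\end{equation}
it maps $1+t^2S[[t]]$ bijectively onto $t^2S[[t]]$.

\subsection{Darboux charts}
Let $r(a,b)=r_{\vf}(a,b)$ be the $1$-form (\ref{r}).

\begin{defi}
A chart on a patch $S$ is a frame $c=(x_1,\dots,x_n,y_1,\dots,y_n)$
such that
$$
\om=\sum\dl x_i\wedge\dl y_i\,,\qquad \alpha-\sum r(x_i,y_i)\in dS\,.
$$
We denote by $A_c$ the algebra (\ref{Moyal}) in which
$x_i*y_i=q\,y_i*x_i$ and all other pairs of coordinates commute.
\end{defi}

\begin{pred}\label{Darboux}
Some cover $S^0$ of $R_p$ has a chart.
\end{pred}
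{\bf Proof.} Let $S^0$ be the product of the completions of $R_p$ at
all maximal ideals. It is a cover because $R/p$ is noetherian and its
Frobenius is finite. It suffices to find a chart on one factor $S$.

Let $W$ be the ring of Witt vectors of the residue field. By its
universal property there is a surjection $S\to W$ commuting with the
Frobenius lifts. If $J$ is the kernel, then $S=W[[s_1,\dots,s_{2n}]]$,
$J=(s)$, and $\vf(J)\subset pJ+J^p$. Give $s_i$ and $ds_i$ weight one.
Then $\vf^*$ preserves the weight filtration on forms and is divisible
by $p^w$ on the graded piece of weight $w$.

Choose $x_i,y_i\in1+J$ such that $\eta=\om-\sum\dl x_i\wedge\dl y_i$ has
weight $\ge3$. Put $\beta=\alpha-\sum r(x_i,y_i)$. By (\ref{dr}),
\begin{equation}\label{eta}
d\beta=\eta-p^{-2}\vf^*\eta\,.
\end{equation}
So the components of $\beta$ of weights $1$ and $2$ are closed, and
therefore exact.

Suppose that, modulo exact forms, $\beta$ has weight $\ge k+1$, where
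$k\ge2$. Multiply $x_i$ by $1+u_i$ and $y_i$ by $1+v_i$, with
$u_i,v_i\in J^k$. By (\ref{dr}), up to an exact form of weight $\ge k+1$
and terms of weight $\ge k+2$, this subtracts from $\beta$ the form
$$
\sum\big(r(1+u_i,y_i)-r(1+v_i,x_i)\big)\,.
$$
Its component of weight $k+1$ is additive in $(u,v)$ and is congruent
to $\sum(u_idy_i-v_idx_i)$ modulo $p$. Hence this component takes all
values, and we can raise the weight of $\beta$. In the $J$-adic limit
$\beta$ is exact, so $\eta=p^{-2}\vf^*\eta$. The lowest component of
$\eta$ has weight $\ge3$ and is therefore infinitely divisible by $p$.
Thus $\eta=0$. $\Box$

\subsection{Admissible isomorphisms}
\begin{defi}
Let $c,c'$ be charts on $S$. An integral equivalence $g:A_c\to A_{c'}$
is central if $g\,\vf_c^m\equiv\vf_{c'}^m$ modulo $\Phi_m$ for all
$m\ge1$. It is admissible if it is central and $g=1+O(t^2)$.
\end{defi}
By the testing principle it is enough to check centrality on a frame.
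So centrality is preserved by maps of patches and can be checked on a
cover.

\begin{pred}\label{exist}
Any two charts on $S$ are related by an admissible isomorphism over some
cover of $S$.
\end{pred}
{\bf Proof.} We quantize the graph of the identity map.

{\it Step 1: a generating function.} For $1\le i\le n$ choose
$(X_i,Y_i)$ among $(x_i,y_i)$ and $(y_i,x_i^{-1})$, and choose
$(X_{n+i},Y_{n+i})$ among $(y'_i,x'_i)$ and $(x'_i,y_i'^{-1})$. For
every choice
\begin{equation}\label{graph}
\sum_{i=1}^{2n}\dl X_i\wedge\dl Y_i=0\,,\qquad
\sum_{i=1}^{2n}r(X_i,Y_i)\in dS\,.
\end{equation}
A Lagrangian subspace is always transversal to one of the coordinate
Lagrangian subspaces. So, after passing to a Zariski cover, we may
assume that $X$ is a frame. From now on $\pa_i,\ga_i,\phi,\ell$ refer to
$X$. The first equation in (\ref{graph}) says that $\pa_i\log Y_j$ is
symmetric. By proposition \ref{change}, the second one holds with
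$\vf_X$ in place of $\vf$. Since
$r_{\vf_X}(X_i,Y_i)=-\ell(Y_i)\,\dl X_i$, there is $P\in S$ such that
$$
\ell(Y_i)=\pa_iP\,.
$$

{\it Step 2: a bimodule.} Put $\Delta_i=\ga_i^{1/2}-\ga_i^{-1/2}$. The
operator $\Delta_i/(q^{1/2}-q^{-1/2})$ is integral, $\tau$-invariant,
and equal to $\pa_i+O(t^2)$. By (\ref{ell}) there are unique
$F_i\in Y_i(1+t^2S[[t]])$ with
\begin{equation}\label{Dwork}
\ell(F_i)=\frac{\Delta_iP}{q^{1/2}-q^{-1/2}}\,,
\end{equation}
and they are $\tau$-invariant. They satisfy
$$
\frac{\ga_j^{1/2}F_i}{\ga_j^{-1/2}F_i}=
\frac{\ga_i^{1/2}F_j}{\ga_i^{-1/2}F_j}\,,
$$
because the ratio of the two sides is $1+O(t^2)$ and is killed by
$\ell$. This identity means that the operators
$$
\hat Y_i=\ga_i^{-1/2}\circ F_i\circ\ga_i^{-1/2}
$$
commute. Let $\hat X_i$ be multiplication by $X_i$. Then
$\hat X_i\hat Y_j=q^{\delta_{ij}}\hat Y_j\hat X_i$. By proposition
\ref{extend}, the first $n$ pairs define a left action of $A_c$ on
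$S[[t]]$, and the other $n$ pairs define a commuting right action of
$A_{c'}$. The element $1$ is a free generator for each action. So the
equation $f\cdot1=1\cdot g(f)$ defines an integral equivalence
$g:A_c\to A_{c'}$.

{\it Step 3: centrality.} Let $\zeta$ have order $p^m$. At $q=\zeta$ the
operator $\hat Y_i^{p^m}$ is multiplication by $N_m(\zeta)$, where
$$
N_m(q)=\prod_{|j|<p^m/2}\ga_i^jF_i\,.
$$
We claim that $N_m(\zeta)=\vf_X^m(Y_i)$. This is clear for $m=0$. For
$m\ge1$, equation (\ref{Dwork}) gives
$$
\ell(N_m)=\frac{\ga_i^{p^m/2}-\ga_i^{-p^m/2}}{q^{1/2}-q^{-1/2}}\,P\,,
$$
which vanishes at $q=\zeta$. Therefore
$$
N_m(\zeta)^p=\vf_X(N_m(\zeta^p))=\vf_X(N_{m-1}(\zeta^p))^p\,.
$$
By induction, $\epsilon=N_m(\zeta)/\vf_X^m(Y_i)$ satisfies
$\epsilon^p=1$. It is $\tau$-invariant and congruent to $1$ modulo
$\zeta-1$. Suppose that $\epsilon=1+(\zeta-1)^ku$, where $u$ is nonzero
in the reduced ring $S/p$. In $\epsilon^p-1$ the terms $p(\zeta-1)^ku$
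and $(\zeta-1)^{pk}u^p$ must have the same order, so $k=p^{m-1}$ is odd.
But $\tau$-invariance forces $k$ to be even. Hence $\epsilon=1$.

By the testing principle, at $q=\zeta$ the left action of $\vf_c^m(f)$
and the right action of $\vf_{c'}^m(f)$ both equal multiplication by
$\vf_X^m(f)$. Thus $g$ is central.

{\it Step 4: symmetrization.} The involution $\tau$ reverses both
products, so $\bar g=\tau g\tau$ is again a central equivalence. The
square root of a central automorphism, defined by the binomial series,
is a central automorphism. Hence
\begin{equation}\label{symm}
g\,(g^{-1}\bar g)^{1/2}
\end{equation}
is central. It commutes with $\tau$, so it has no term of order $t$.
$\Box$

\begin{pred}\label{aut}
Let $k\ge2$. A vector field $\xi$ occurs in an admissible automorphism
$a=1+t^k\xi+O(t^{k+1})$ of $A_c$ if and only if $i_{\xi}\om\in\cB(S)$.
Every admissible automorphism is a $p$-adic limit of automorphisms
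$\Ad(w)$ with $w\in1+tA_c$.
\end{pred}
{\bf Proof.} Let $i_{\xi}\om\in\cB(S)$. Then
$\xi=\sum_j\{f_j,\,\cdot\,\}$ with $f_j\in S$ and $df_j\to0$. The
operator $[f_j,\,\cdot\,]$ depends only on $df_j$, so it tends to zero.
Hence $\prod_j\Ad(1+t^{k-1}f_j)$ converges to an admissible automorphism
with the leading term $\xi$. The last assertion will follow from the
converse by successive approximation.

For the converse we reduce to a commutative problem. Put $X=(x,y)$ and
$Y=(y,x)$. Let $\hat X_i,\hat Y_i$ be left multiplication by
$a(x_i),a(y_i)$ in $A_c$, and let $\hat X_{n+i},\hat Y_{n+i}$ be right
multiplication by $y_i,x_i$. These operators satisfy the same relations
as in step 2 above. By proposition \ref{extend} with $\Pi=0$, the
$\hat X_i$ define an action of the commutative ring $S[[t]]$. Put
$T(f)=\hat f(1)$. Then $T^{-1}\hat X_iT=X_i$, and
$$
T^{-1}\hat Y_iT=U_iY_i\,\ga_i^{-1}
$$
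for some functions $U_i$, because $T^{-1}\hat Y_iT\ga_i$ commutes with
all $X_j$.

For $a=1$ all $U_i$ are $1$. In general $T$ differs from its value for
$a=1$ by $t^k\xi'+O(t^{k+1})$, where $\xi'$ is the derivation with
$\xi'(x_i)=\xi(x_i)$ and $\xi'(y_i)=0$. The equations
$T(U_iY_i)=\hat Y_i(1)$ now give $U_i=1+t^ku_i+O(t^{k+1})$, where
$u_i=\xi(y_i)/y_i$ and $u_{n+i}=-\xi(x_i)/x_i$. In other words,
$$
\theta:=\sum u_i\,\dl X_i=-i_{\xi}\om\,.
$$

The $\hat Y_i$ commute, so $(U_i)$ is a multiplicative $1$-cocycle of
the group $\Z^{2n}$ acting by the $\ga_i^{-1}$. Since $a$ is central,
the operators $\hat Y_i^{p^m}$, $\hat Y_{n+i}^{p^m}$ coincide modulo
$\Phi_m$ with $\hat X_{n+i}^{p^m}$, $\hat X_i^{p^m}$. It follows that
$\prod_{0\le j<p^m}\ga_i^{-j}U_i$ equals $1$ at all roots of unity of
order dividing $p^m$, and hence modulo $q^{p^m}-1$. Thus
$V_i=\ell(U_i)$ defines an additive $1$-cocycle of the finite group
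$(\Z/p^m)^{2n}$ with values in $S[q]/(q^{p^m}-1)$.

By (\ref{decomp}) this module is a direct sum of modules induced from
torsion free trivial modules. Its $H^1$ vanishes by Shapiro's lemma. So
$V_i\equiv(\ga_i^{-1}-1)b_m$ modulo $q^{p^m}-1$ for some
$b_m\in S[[t]]$, and
$$
V_i=\lim_m\,(\ga_i^{-1}-1)b_m\,.
$$
Write $\ga_i^{-1}-1=-tW_i\pa_i$ with $W_i\in1+t\Q[\pa_i][[t]]$. Then
$t\,\pa_ib_m$ tends to $-W_i^{-1}V_i$. Comparing the coefficients of
$t^k$ and using (\ref{ell}), we obtain
$$
(1-p^{k-2}\vf_c^*)\,\theta\in\cB(S)\,.
$$
The operator $\vf_c^*$ preserves $\cB(S)$ and is divisible by $p$ on
$1$-forms. Summing the geometric series gives $\theta\in\cB(S)$. $\Box$

\subsection{Comparison with the Fedosov quantization}
In this subsection we work over $K=S[1/p]$. A chart $c$ determines a
flat symplectic connection $\nabla_c$, whose Fedosov product is the Moyal
product $*_c$ of $A_c$. The difference $\Gamma=\nabla-\nabla_c$ is a
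symmetric $3$-tensor.

We use the standard equivalence $E_c$ from $*_{\nabla}$ to $*_c$
\cite[section 5.5]{F}. In the notation of \cite[section 3.1]{D}, one
writes the Fedosov connection as $d-\delta+\h^{-1}[\rho,\,\cdot\,]$ and
conjugates flat sections by the solution of
$U=1+\delta^{-1}(dU-\h^{-1}U\circ\rho)$. So the coefficient of $\h^k$
in $E_c$ is a universal polynomial over $\Q$ in the derivatives of
$\Gamma$ and of the argument. It has weight $2k$, if $\Gamma$ and each
derivative are given weight one. Both products are reversed by $\tau$.
Applying (\ref{symm}), which preserves the universal form, we may
assume that $E_c$ commutes with $\tau$. In particular $E_c=1+O(\h^2)$.

The operator $\h^{-1}[f,\,\cdot\,]$ depends only on $df$. Its formula
therefore defines a derivation $D_{\beta}$ of $*_c$ for every closed
form $\beta\in\Om^1_K[[\h]]$. Any derivation given by a series of
differential operators is of this form: $\beta$ is read off from its
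values on $\log x_i$ and $\log y_i$. Thus every self-equivalence is
uniquely
$$
a=\exp D_{\beta}\,,\qquad \beta=\sum_{k\ge1}\h^k\beta_k\,.
$$
We call $\beta$ the {\it flux} of $a$. The commutator of two such
derivations corresponds to an exact form. So, modulo exact forms, the
flux is additive. It is also invariant modulo exact forms under
conjugation by equivalences, since these fix constants.

Let $\cH$ be the group of all $a$ with $\beta_k\in\cB(S)[1/p]$ for
$k\ge2$. It is stable under conjugation by equivalences and by $\tau$,
and under taking square roots. By proposition \ref{acyclic}, membership
in $\cH$ can be checked on a cover. The flux of $\Ad(w)$ is
$\h\,d(\log_*w)$. Hence $\cH$ contains every $p$-adic limit of
automorphisms $\Ad(w_j)$, provided that $w_j=1+O(\h)$ and each
coefficient of $w_j$ stays bounded. In particular it contains all
admissible automorphisms.

\begin{pred}\label{compare}
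If $g:A_c\to A_{c'}$ is admissible, then $E_cE_{c'}^{-1}g\in\cH$.
Moreover, for each $k$ and all $p$ larger than a bound depending only
on $k$ and $(R,\om,\nabla)$, the operators $E_c$ are integral modulo
$\h^{k+1}$, and the coefficients $\beta_2,\dots,\beta_k$ of the flux of
this automorphism lie in $\cB(S)$.
\end{pred}
{\bf Proof.} By the properties of $\cH$, it suffices to treat the
equivalence $g$ constructed in step 2 of proposition \ref{exist}.

Let $\Sigma$ be a formal symbol with $\pa_i\Sigma=\log Y_i$. Its
derivatives $\Sigma_{\mu}$, $|\mu|\ge2$, are elements of $S$. Repeat
step 2 over $K$, replacing $F_i$ by
$$
F_i^0=\exp(\Delta_i\Sigma/\h)\in Y_i(1+\h^2K[[\h]])\,.
$$
Call the resulting equivalence $g^0$. We compare $g$ with $g^0$ first.
Write $(q^{1/2}-q^{-1/2})^{-1}=\h^{-1}+\sum_{k\ge1}\lambda_k\h^k$ and
put
$$
\sigma_j=\sum_{k\ge1}\lambda_k\h^k\sum_{0\le l<j}
p^{(k-1)l}\vf_X^l(P)\,.
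$$
Extend $\ell$ to $1+\h^2K[[\h]]$ as $(1-\phi/p)\log$. This map is
bijective onto $\h^2K[[\h]]$, with a continuous inverse. We have
$\ell(F^0_i)=\Delta_iP/\h$ and
$$
(1-\phi/p)\sigma_j=\sum_{k\ge1}\lambda_k\h^k
\big(P-p^{(k-1)j}\vf_X^j(P)\big)\,.
$$
Since $\Delta_i\vf_X^j(P)\to0$, equation (\ref{Dwork}) shows that
$F_i=\lim_jF_i^0\exp(\Delta_i\sigma_j)$. Inserting the factor
$\exp(\Delta_i\sigma_j)$ conjugates the bimodule by $e^{\sigma_j}$. This
amounts to replacing its generator $1$ by $e^{-\sigma_j}=w_j\cdot1$.
So $g=\lim g^0\Ad(w_j^{-1})$. The coefficients of $w_j$ stay bounded,
and therefore $(g^0)^{-1}g\in\cH$.

It remains to consider $a=E_cE_{c'}^{-1}g^0$. In the bimodule defining
$g^0$ we have $\hat Y_i=\exp(\pa_i\Sigma-\h\pa_i)$. Hence $g^0$, like
$E_c$ and $E_{c'}$, has universal coefficients in the graded ring $\cP$
of Appendix B, and its coefficient of $\h^k$ has weight $2k$. Here we
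invert the determinants of the matrices expressing $\dl c$ and
$\dl c'$ through $\dl X$. Thus the flux of $a$ has
$\beta_k=\sum b_i\,\dl X_i$, with $b_i\in\cP$ of weight $2k-1$. The
construction of $a$ applies to arbitrary complex formal power series
$\Sigma,\Gamma$ for which the two determinants are invertible. So the
identities $\pa_ib_j=\pa_jb_i$ hold in $\cP$ itself. By proposition
\ref{Poincare}, $\beta_k$ has a primitive in $\cP$ for $k\ge2$. Hence
$a\in\cH$.

Modulo $\h^{k+1}$, all denominators in this argument come from $\nabla$
and from finitely many universal rational numbers. These are the
coefficients of $E_c$, $g^0$, the primitives in $\cP$, the exponential,
logarithm and Campbell--Hausdorff series, and the $\lambda_j$. This
proves the second assertion. $\Box$

\medskip\noindent
{\bf Proofs of theorems 1 and 2.}
Let $c$ be the chart on the cover $S^0$ of proposition \ref{Darboux}.
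Let $S^j$ be the $(j+1)$-st completed tensor power of $S^0$ over $R_p$.
We denote pull-backs to $S^j$ by lower indices.

{\it Step 1: descent.} By proposition \ref{exist} there is an admissible
isomorphism $A_{c_1}\to A_{c_0}$ over a cover of $S^1$. Suppose that its
two pull-backs agree modulo $t^k$, where $k\ge2$. By proposition
\ref{aut}, their difference in order $k$ is a \v Cech $1$-cocycle with
values in $\cB$. By proposition \ref{acyclic} it is a coboundary, and by
proposition \ref{aut} it can be removed by an admissible automorphism.
In the limit the isomorphism descends to an admissible $g_{01}$ over
$S^1$.

In the same way, the leading term of the admissible automorphism
$g_{01}g_{12}g_{02}^{-1}$ is a $2$-cocycle with values in $\cB$. After
successive corrections we get
$$
g_{01}g_{12}=g_{02}\,.
$$
Integral differential operators killing $1$ form an acyclic functor. So
$g_{01}=e_0e_1^{-1}$ for an integral series $e=1+O(t^2)$ over $S^0$ with
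$e(1)=1$. The product $e^{-1}(e(\cdot)*_ce(\cdot))$ has equal pull-backs
to $S^1$. It therefore descends to an integral star-product $\star_p$
on $R_p[[t]]$.

{\it Step 2: roots of unity.} Since $g_{01}$ is central, the map
$e^{-1}\vf_c^m$ descends modulo $\Phi_m$ to a central homomorphism
$$
\Fr:R_p[\zeta]\to(R_p[\zeta],\star_p)\,.
$$
Property 1 of theorem 2 is clear. The congruence in property 2 does not
depend on the lifts, so we may check it in $A_c$. There it follows from
(\ref{decomp}): the product $\vf_c^m(a)*\vf_c^m(b)$ is obtained by
applying $\vf_c^m$ to the Moyal product of $a$ and $b$ with the
parameter $q^{p^{2m}}$.

Modulo $\zeta-1$ the map $\Fr$ is the $m$-th power of Frobenius, which
is finite and flat of degree $p^{2nm}$. By completeness and the absence
of torsion, the target of $\Fr$ is projective of this rank. Its base
change to $S^0[\zeta]$ maps to $A_c/\Phi_m$. This map is an isomorphism,
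because modulo $\zeta-1$ it is an iterated relative Frobenius. By
(\ref{decomp}), $A_c/\Phi_m$ is the tensor product over $S^0[\zeta]$ of
the symbol algebras
$$
\langle u,v\mid u^{p^m}=x_i,\ v^{p^m}=y_i,\ uv=\zeta vu\rangle\,.
$$
Its center is $S^0[\zeta]$, and it is Azumaya after inverting $p$.
Faithfully flat descent now gives all assertions of theorem 2 for
$\star_p$.

{\it Step 3: inverting $p$.} Put $E=E_c$. By proposition \ref{compare},
$g_{01}E_1E_0^{-1}$ lies in $\cH$, and it equals $1+O(\h^2)$. Its
leading term is a $1$-cocycle with values in $\cB[1/p]$. We remove it by
multiplying $E$ by $\exp(\h^kD_{\beta})$ with
$\beta\in\cB(S^0)[1/p]$, and repeat. In the limit $g_{01}E_1=E_0$. Then
$G_p=e^{-1}E$ descends to an equivalence from $*_{\nabla}$ to $\star_p$
over $R_p[1/p]$. We choose $\beta\in\cB(S^0)$ whenever the cocycle has
values in $\cB$. By the second assertion of proposition \ref{compare},
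for each $k$ the operator $G_p$ is then integral modulo $t^k$ for all
but finitely many $p$.

{\it Step 4: all primes together.} We construct $G=1+O(t^2)$ over
$R_{\Q}$ such that $G_pG^{-1}$ is integral for every $p\nmid N$. Suppose
that this holds modulo $t^k$, and let $C_p$ be the coefficient of $t^k$
in $G_pG^{-1}$. It is integral for almost all $p$. Let $L$ be the
projective $R$-module of integral differential operators killing $1$.
Then
$$
L_{\Q}/L=\bigoplus_{p\nmid N}
\big(R_p[1/p]\otimes_RL\big)/\big(R_p\otimes_RL\big)\,.
$$
So there is $C\in L_{\Q}$ such that all $C_p-C$ are integral. We
replace $G$ by $(1+t^kC)G$ and pass to the limit in $k$.

Let $\star$ be the image of $*_{\nabla}$ under $G$. For each $p\nmid N$
it is related to $\star_p$ by an integral equivalence. Hence $\star$ is
integral, and it inherits the maps $\Fr$ with all their properties.
$\Box$

\section{Concluding remarks}
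First, on a variety over a number field, a section of $\mathcal K_2$ is
given by finitely many units and finitely many relations among their
symbols. It therefore extends to a model over some $\Z[1/N]$. Milnor and
Quillen $K_2$ agree for the local rings of such a variety, so we obtain
the following.

\begin{cor}
Let $M$ be a smooth affine variety over a number field, and let
$\kappa\in K_2(M)$ be such that $\dl\kappa$ is symplectic. Then there
is $N$ such that the Fedosov quantization of $M$ is defined over
$\Z[1/N][[q-1]]$ and has the properties of theorem 2. $\Box$
\end{cor}

Second, the Tate condition is necessary for theorem 2, at least modulo
$p$.

\begin{pred}\label{converse}
Let $\om$ be any symplectic form, let $\star$ be an integral
star-product, and let $\zeta$ have order $p\nmid N$. Suppose that every
$p$-th power in $R/p$ lifts to the center of $A_{\zeta}$. Then
$\om-p^{-2}\vf^*\om$ is exact modulo $p$.
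\end{pred}
{\bf Proof.} Put $\pi=\zeta-1$ and $H_f=\{f,\,\cdot\,\}$. For commuting
variables, $u^p-v^p=(u-v)^p+p(u-v)Q(u,v)$, where $Q$ has integer
coefficients and $Q(v,v)=v^{p-1}$. Apply this to left and right
multiplication by $f$. Since $p\equiv-\pi^{p-1}$ modulo $\pi^p$, we get
$$
[f^{\star p},\,\cdot\,]\equiv\pi^p(H_f^p-f^{p-1}H_f)\mod\pi^{p+1}\,.
$$
The Poisson center of $R/p$ consists of the $p$-th powers. So we can
successively subtract central elements from $f^{\star p}$ until it
becomes divisible by $\pi^{p-1}$. Hence $H_f^p-f^{p-1}H_f$ is a
Hamiltonian vector field modulo $p$.

The Cartier operator $C$ satisfies
$C(i_{\xi^p}\om-L_{\xi}^{p-1}i_{\xi}\om)=i_{\xi}C\om$
\cite[section 2]{BK}. For $\xi=H_f$ we have $L_{\xi}i_{\xi}\om=0$, and
so $i_{\xi}C\om=C(f^{p-1}i_{\xi}\om)=i_{\xi}\om$. Thus $C\om=\om$. This
is the assertion, since $p^{-2}\vf^*$ induces $C^{-1}$ on $2$-forms.
$\Box$
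\medskip

Finally, the Hochschild cohomology of a quantum torus is computed by the
Koszul complex of the operators $\ga_i-1$. This is the $q$-De Rham
complex \cite{Sch} with its differential multiplied by $q-1$. We expect
the Hochschild cohomology of $A$ to be related in the same way to the
$q$-De Rham cohomology of Bhatt and Scholze \cite{BS}. That would be an
integral form of the main theorem of \cite{D}. We do not prove it here.

\section*{Appendix A. The symbol map}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
Let $S$ be a patch with a Frobenius lift $\psi$. Following \cite{Kato},
for units $a,b$ put $\ell_{\psi}(a)=p^{-1}\log(a^p/\psi(a))$ and
\begin{equation}\label{r}
r_{\psi}(a,b)=\ell_{\psi}(a)\,\dl b-\ell_{\psi}(b)\,p^{-1}\dl\psi(a)\,.
\end{equation}
This integral $1$-form is bimultiplicative in $a,b$. The identity
$d\ell_{\psi}(a)=\dl a-p^{-1}\dl\psi(a)$ gives
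\begin{equation}\label{dr}
\begin{gathered}
d\,r_{\psi}(a,b)=(1-p^{-2}\psi^*)(\dl a\wedge\dl b)\,,\\
r_{\psi}(a,b)+r_{\psi}(b,a)=d\big(\ell_{\psi}(a)\ell_{\psi}(b)\big)\,.
\end{gathered}
\end{equation}

\begin{pred}\label{change}
If $\sum\dl a_i\wedge\dl b_i=0$ and $z$ is a frame, then
$\sum r_{\vf}(a_i,b_i)-\sum r_{\vf_z}(a_i,b_i)\in dS$.
\end{pred}
{\bf Proof.} Write $\vf(z_i)=z_i^p(1+pv_i)$. The homomorphisms
$$
\psi_s(f)=\sum_{\mu}\vf_z\Big(\binom{\pa}{\mu}f\Big)(psv)^{\mu}
\in S[[ps]]
$$
join $\psi_0=\vf_z$ to $\psi_1=\vf$. Regard
$\sum r_{\psi_s}(a_i,b_i)$ as a form in which $s$ is also a variable.
By (\ref{dr}) it is closed. Hence the difference in question is the
differential of
$$
\sum_i\int_0^1\ell_{\psi_s}(b_i)\,\pa_s\ell_{\psi_s}(a_i)\,ds\,.
$$
For every unit $a$ we have $\pa_s\ell_{\psi_s}(a)\in S[[ps]]$. So the
integral is a sum of elements of $S$ multiplied by the numbers
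$p^j/(j+1)$ and $p^{j+k}/((k+1)(j+k+2))$, $j,k\ge0$. For $p\ge5$ these
numbers are $p$-integral and tend to zero. $\Box$

\begin{pred}\label{K2}
A form coming from $K_2$ is a Tate form.
\end{pred}
{\bf Proof.} Choose a Frobenius lift $\vf$ of $R_p$, which is possible
by smoothness. We first check that $r_{\vf}(a,1-a)\in\cB(S)$ if $a$ and
$1-a$ are units. This form depends on $\vf$ only through $\vf(a)$. Join
$\vf(a)$ to $a^p$ by a segment and argue as in proposition \ref{change}.
Modulo $dS$ the form becomes $f(a)\,\dl a$, where
$$
f(z)=\frac1p\log\frac{1-z^p}{(1-z)^p}\equiv
\frac1{1-z^{p^m}}\sum_{0<k<p^m,\ p\nmid k}\frac{z^k}{k}\mod p^m\,.
$$
This congruence of rational functions is verified by expanding at $z=0$.
Replacing $1/k$ by $1/k^2$ gives a primitive of $f(z)\,\dl z$ modulo
$p^m$, as required.

Now let $\om=\dl\kappa$. On each set of a finite affine cover, write
$\kappa$ as a sum of symbols and take the corresponding sum of forms
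(\ref{r}). By (\ref{dr}) this solves (\ref{Tate}) locally. On overlaps
the solutions differ by sections of $\cB$. By proposition \ref{acyclic}
they can be corrected by sections of $\cB$, which are closed, so as to
agree. $\Box$

\section*{Appendix B. A Poincar\'e lemma for differential polynomials}
Let $\cP$ be the polynomial ring over $\Q$ in variables $\Sigma_{\mu}$,
$|\mu|\ge2$, and $\Gamma^I_{\mu}$, $|\mu|\ge0$, with some nonzero
polynomial in the $\Sigma_{\mu}$, $|\mu|=2$, inverted. Here $\mu$ is a
multi-index with $2n\ge2$ entries, and $I$ runs over a finite set. The
derivation $\pa_i$ adds $e_i$ to $\mu$. Give $\Sigma_{\mu}$ the weight
$|\mu|-2$ and $\Gamma^I_{\mu}$ the weight $|\mu|+1$. The following is a
weighted version of the usual exactness of the variational bicomplex.

\begin{pred}\label{Poincare}
Let $b_1,\dots,b_{2n}\in\cP$ have weight $w\ge2$ and satisfy
$\pa_ib_j=\pa_jb_i$. Then $b_i=\pa_iH$ for some $H\in\cP$.
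\end{pred}
{\bf Proof.} Let $\delta$ be the K\"ahler differential of $\cP$. Let $V$
be the free $\cP$-module on the symbols $\delta\Gamma^I_{\mu}$ and
$\delta\Sigma_{\mu}$, where we now allow all $\mu$. It contains
$\Om^1_{\cP}$, and the $\pa_i$ act on it by the Leibniz rule. Filter $V$
by $|\mu|$. The associated graded module is free over the polynomial
ring in the $\pa_i$. Hence the Koszul complex of the $\pa_i$ on $V$ has
$H^0=H^1=0$.

The vanishing of $H^0$ shows that an element of $\cP$ killed by all
$\pa_i$ is a rational number. In particular it is zero if its weight is
positive. The vanishing of $H^1$ gives $\lambda\in V$ of weight $w-1$
with $\delta b_i=\pa_i\lambda$. The coefficient of $\delta\Sigma_0$ in
$\lambda$ is killed by all $\pa_i$ and has positive weight, so it
vanishes. The same then holds for the coefficients of the
$\delta\Sigma_{e_j}$. Thus $\lambda\in\Om^1_{\cP}$, and we can evaluate
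it on derivations.

We have $\pa_j(\lambda(\pa_i))=\pa_ib_j=\pa_jb_i$, whence
$\lambda(\pa_i)=b_i$. Let $\varepsilon$ be the derivation multiplying
each homogeneous element by its weight. Since
$[\pa_i,\varepsilon]=-\pa_i$,
$$
\pa_i(\lambda(\varepsilon))=\varepsilon(b_i)-\lambda(\pa_i)
=(w-1)\,b_i\,.\qquad\Box
$$

\end{document}
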